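\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\gl}{{\mathfrak l}}
\newcommand{\gn}{{\mathfrak n}}
\newcommand{\gq}{{\mathfrak q}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

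\begin{document}

\title[Quotients of $p$-adic CM periods]{Transcendence of quotients of $p$-adic periods of abelian varieties with complex multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An algebraic cycle on the reduction of a variety has coordinates in de Rham cohomology, known as Andr\'e's $p$-adic periods. Ancona and Fr\u{a}\c{t}il\u{a} \cite{AF} asked whether the class of the cycle lifts to characteristic zero whenever these coordinates are algebraic.

In this paper, we give a positive answer for cycles of codimension at most two on all abelian varieties with complex multiplication, at every prime unramified in the CM field. The main step is the transcendence of a quotient of two periods, which we prove with an auxiliary function vanishing along a Hecke orbit. For Fermat curves, this determines exactly when a quotient of two $p$-adic Beta values is algebraic.
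\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}

Let $p$ be a prime, and fix embeddings of $\Qb$ into $\C$ and $\Qb_p$. Let $L\subset\Qb$ be a CM field which is Galois over $\Q$, with group $\cG$. Denote by $c\in\cG$ the complex conjugation and by $\cD\subset\cG$ the decomposition group at $p$. We assume throughout that $p$ is unramified in $L$.

Let $A$ be an abelian variety over $\Qb$ with complex multiplication by a product $\cE$ of CM fields which embed into $L$. It has good reduction $\bar A$. By the crystalline comparison \cite{BO}, an algebraic cycle on $\bar A$ has a class in $H^*_{\dR}(A/\Qb)\otimes\Qb_p$. We write $Z(\bar A)$ for the $\Qb$-span of these classes.

The space $H^1_{\dR}(A/\Qb)$ has a basis of eigenvectors $\omega_\psi$ indexed by the homomorphisms $\psi:\cE\to L$. Put $\Phi_\psi(\sigma)=1$ if $\omega_{\sigma\psi}$ is holomorphic, and $\Phi_\psi(\sigma)=0$ otherwise. This function on $\cG$ is a CM type of $L$. A {\sl monomial} is a product $\omega_{\psi_1}\wedge\dots\wedge\omega_{\psi_{2m}}$ of distinct basis vectors, and its {\sl character} is
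\[
\chi=\Phi_{\psi_1}+\dots+\Phi_{\psi_{2m}}-m .
\]
The monomials with $\chi=0$ span the same space as the Hodge classes \cite{Pohlmann}. We call a function $\chi:\cG\to\Z$ {\sl balanced} if $\chi(c\sigma)=-\chi(\sigma)$ and the sum of $\chi$ over every coset $\cD\sigma$ is zero.

We will use the following recent theorem of OpenAI \cite{OAI}.
\begin{equation}\label{equ_hodge}
\text{\sl Every Hodge class on an abelian variety with CM is algebraic.}
\end{equation}
It allows us to label the periods by their characters.

\begin{prop}\label{prop_theta}
There is a homomorphism $\theta$ from the group of balanced functions to $\Qb_p^*/\Qb^*$ with the following property. If a monomial with character $\chi$ occurs with a coefficient $z\neq0$ in an element of $Z(\bar A)$, then $\chi$ is balanced and $z$ represents $\theta(\chi)$.
\end{prop}

\begin{proof}
Let $e$ be the monomial. The group $\cE^*$ acts on distinct monomials by distinct characters, so $ze\in Z(\bar A)$. Over a large finite field $\F_q$, the Frobenius of $\bar A$ is an element $\pi\in\cE$ which acts on $ze$ by $q^m$. Thus $\prod_i\sigma\psi_i(\pi)=q^m$ for all $\sigma\in\cG$. By the Shimura--Taniyama formula \cite{Tate}, the valuation of $\sigma\psi(\pi)$ divided by that of $q$ is the mean of $\Phi_\psi$ over $\cD\sigma$. Hence $\chi$ is balanced.

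We next show that every balanced function occurs. Suppose first that $|\chi|\le1$. Then $\chi=\Phi_1-\Phi_2$ for two CM types. Let $A_1,A_2$ have CM by $\cO_L$ with these types. Their Frobenius elements have a common power, by the same formula, so Tate's theorem gives an $L$-linear isogeny $f:\bar A_1\to\bar A_2$. Let $\omega_i$ be the basis vector of $H^1_{\dR}(A_i/\Qb)$ attached to the identity of $L$, and define $\theta(f)\in\Qb_p^*$ by
\begin{equation}\label{equ_theta_f}
f^*\omega_2=\theta(f)\,\omega_1 .
\end{equation}
The divisor class on $\bar A_1\times\bar A_2$ which corresponds to $f$ under a polarization of $A_2$ contains a monomial with character $\chi$. Its coefficient lies in $\theta(f)\Qb^*$.

For a general $\chi$, choose a balanced function $\epsilon$ which equals $\pm1$ where $\chi$ is odd and $0$ elsewhere. If $c\in\cD$, only the condition $\epsilon(c\sigma)=-\epsilon(\sigma)$ has to be met. If $c\notin\cD$, then $c$ pairs off the cosets, and each coset contains an even number of points where $\chi$ is odd. So $\epsilon$ exists, and
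\begin{equation}\label{equ_split}
\chi=\chi_1-\chi_2,\qquad \chi_1=\frac{\epsilon+\chi}{2},\quad \chi_2=\frac{\epsilon-\chi}{2}.
\end{equation}
By induction on $\max|\chi|$, the function $\chi$ is a sum of balanced functions bounded by $1$. It therefore occurs in an exterior product of divisor classes.

Finally, let $ze\in Z(\bar A)$ and $z'e'\in Z(\bar A')$ be non-zero with opposite characters. The monomial complementary to $e\otimes e'$ on $A\times A'$ has character $0$. By \eqref{equ_hodge} it is a $\Qb$-linear combination of classes of cycles, and these cycles specialize. Intersecting with $zz'\,e\otimes e'$ gives $zz'\in\Qb$. So the class of $z$ depends only on $\chi$, and exterior products show that it is multiplicative.
\end{proof}

The numbers $\theta(\chi)$ are the $p$-adic periods introduced by Andr\'e \cite{Andre95, Andre} for supersingular reduction and by Ancona and Fr\u{a}\c{t}il\u{a} \cite{AF} in general. The $p$-adic period conjecture of \cite{AF} predicts that $\theta(\chi)$ is transcendental for $\chi\ne0$. Its weak form is the question, denoted pGPCw in \cite[Section 3]{AF}, whether an algebraic class on the reduction lifts as soon as it lies in de Rham cohomology over the number field.

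The complex counterparts are much better understood. The linear relations among Beta values were determined by Wolfart and W\"ustholz \cite{WW}. The algebraic relations among complex CM periods are covered by the period theorem announced by OpenAI in December 2026, whose statements are reproduced in \cite{Li}. These statements concern integrals over topological cycles and give no information on $\theta(\chi)$.

The case $|\chi|\le1$ is about a single entry of the matrix of a homomorphism. Cycles of codimension two lead to quotients of two such entries, taken from unrelated pairs of abelian varieties. We settle this quadratic case for every CM field and every decomposition group.

\begin{thm}\label{thm_main}
\textup{(a)} If $\chi\neq0$ is balanced and $|\chi|\le2$, then $\theta(\chi)$ is transcendental.

\textup{(b)} Let $\gamma$ be the class of a cycle with rational coefficients on $\bar A$, of codimension at most $2$ or of dimension at most $2$. If $\gamma\in H^*_{\dR}(A/\Qb)$, then $\gamma$ is the class of a cycle with rational coefficients on $A$.
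\end{thm}

In particular, the question of \cite{AF} has a positive answer for all cycles on $\bar A$ when $\dim A\le5$.

Fermat curves make the theorem explicit. Let $\Gamma_p$ be Morita's $\Gamma$-function, and let $\langle\cdot\rangle$ denote the fractional part. Let $M$ be prime to $p$. We call a pair $a,b\in\frac1M\Z$ {\sl admissible} if none of $a,b,a+b$ is an integer. For such a pair and $u\in(\Z/M\Z)^*$, put
\[
\beta_p(a,b)=\frac{\Gamma_p(a)\Gamma_p(b)}{\Gamma_p(a+b)},\qquad
\varepsilon_{a,b}(u)=\langle ua\rangle+\langle ub\rangle-\langle u(a+b)\rangle .
\]

\begin{thm}\label{thm_beta}
Let $p$ be odd, and let $(a,b)$ and $(a',b')$ be admissible. Then $\beta_p(a,b)/\beta_p(a',b')$ is algebraic if and only if the function $\varepsilon_{a,b}-\varepsilon_{a',b'}$ is invariant under $u\mapsto pu$. The number $\beta_p(a,b)$ itself is algebraic if and only if $\varepsilon_{a,b}$ is invariant.
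\end{thm}

\begin{rem}
We do not prove the whole conjecture. Our method gives nothing for a function $\chi$ which is not a rational multiple of one bounded by $2$; see Remark \ref{rem_limit}. For instance, it does not decide whether $\Gamma_p(1/11)$ is transcendental when $p\equiv3\pmod{11}$.
\end{rem}

In Section \ref{sec_overview}, we state Theorem \ref{thm_quot}, deduce Theorem \ref{thm_main} from it, and describe its proof. In Section \ref{sec_example}, we turn to Fermat curves and prove Theorem \ref{thm_beta}. Section \ref{sec_proof} contains the proof of Theorem \ref{thm_quot}, which does not use \eqref{equ_hodge}.

\section{Overview of the proof}\label{sec_overview}

We keep the notation of Section \ref{sec_intro}. The transcendence statement which we prove directly is the following.

\begin{thm}\label{thm_quot}
Let $A_1,\dots,A_4$ have CM by $\cO_L$ with types $\Phi_1,\dots,\Phi_4$, and let $f:\bar A_1\to\bar A_2$ and $f':\bar A_3\to\bar A_4$ be $L$-linear isogenies. Put $\chi=\Phi_1-\Phi_2$ and $\chi'=\Phi_3-\Phi_4$. Assume that
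\begin{itemize}
\item[(i)] $\chi(\sigma)\chi'(\sigma)\le0$ for all $\sigma\in\cG$;
\item[(ii)] $\chi-\chi'$ takes an odd value.
\end{itemize}
Then $\theta(f)/\theta(f')$ is transcendental.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm_main}]
(a) If all values of $\chi$ are even, then $\theta(\chi)=\theta(\chi/2)^2$, and we replace $\chi$ by $\chi/2$. So we may assume that $\chi$ takes an odd value. The functions in \eqref{equ_split} are bounded by $1$, and $4\chi_1\chi_2=\epsilon^2-\chi^2\le0$. Theorem \ref{thm_quot} applies to $\theta(\chi)=\theta(\chi_1)/\theta(\chi_2)$.

(b) A monomial of degree $2m$ has $|\chi|\le\min(m,\dim A-m)$, which is at most $2$ here. By Proposition \ref{prop_theta} and part (a), every monomial in $\gamma$ has character $0$. So $\gamma$ is a linear combination of Hodge classes. By \eqref{equ_hodge}, it pairs rationally with every Hodge class of complementary degree. This pairing is perfect on Hodge classes. Hence $\gamma$ is a Hodge class, and it is algebraic by \eqref{equ_hodge}.
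\end{proof}

We now describe the proof of Theorem \ref{thm_quot}. The abelian varieties $B=A_1\times A_2$ and $B'=A_3\times A_4$ are points of two unitary Shimura varieties. Through $f$ and $f'$, one form $G$ of $SU(2)$ acts on both reductions. If $\theta(f)/\theta(f')$ is algebraic, there is a $G$-equivariant isomorphism $\iota$, defined over $\Qb$, between a plane in the de Rham homology of $B$ and a plane in that of $B'$. Parallel transport of such isomorphisms is an algebraic foliation. Moving both points by the same element of $G(\Q)$ produces Hecke translates on the same $p$-adic leaf.

We apply the Schneider--Lang method to this foliation and a finite set of Hecke translates. For a translate of prime level $\ell$, only one Galois conjugate in $\ell+1$ has other translates on its leaf, and this is too few. We therefore use all suitable primes between $x$ and $2x$ at once. Then a proportion $\gg(\log x)^{-k}$ of the conjugates behave well at $k$ primes, and each of these has about $x^k$ translates on its leaf. All heights are $O(x)$.

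The outcome is a number field $K$ and, for every large $x$, an integer $t\ge1$ and an algebraic number $\xi\ne0$. Let $\delta$ be the mean of $-\log|\xi'|_p$ over the conjugates $\xi'$ of $\xi$ over $K$. We will show that
\begin{equation}\label{equ_upper}
\delta\le Ctx
\end{equation}
with $C$ independent of $x$, and that
\begin{equation}\label{equ_lower}
\delta\ge t\,x^{3/2}.
\end{equation}
These inequalities are incompatible for large $x$.

\begin{rem}
Several ingredients come from elsewhere. Isogenous points and their heights are central to the proof of the Mahler--Manin conjecture in \cite{BDGP}. Andr\'e \cite{Andre95} related $p$-adic values of solutions of Picard--Fuchs equations to homomorphisms between reductions. The gain from levels with many prime factors is modelled on the extremal sets for GCD sums of G\'al \cite{Gal}. Lemma \ref{lem_charts} below is a local form of Rapoport--Zink uniformization \cite{RZ}, and Lemma \ref{lem_schwarz} is a Schwarz lemma of the kind proved by Robba \cite{Robba}.
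\end{rem}

\begin{rem}\label{rem_limit}
The argument needs a rational subgroup whose Lie algebra is defined over $\Qb$ in de Rham cohomology. The characters occurring in the Lie algebra of a Shimura datum are bounded by $1$, and such a subgroup detects the equality of the periods of two of them. This is the source of the bound $2$.
\end{rem}

\section{Example}\label{sec_example}

In this section, $p$ is odd and $L=\Q(\zeta_M)$. Thus $\cG=(\Z/M\Z)^*$, and $\cD$ is generated by $p$.

\begin{proof}[Proof of Theorem \ref{thm_beta}]
Let $J$ be the Jacobian of the curve $X^M+Y^M=1$. The action of $\mu_M\times\mu_M$ gives $J$ complex multiplication by a product of cyclotomic fields. The standard eigenbasis $\omega_{a,b}$ of $H^1_{\dR}(J/\Q)$ is indexed by the admissible pairs modulo $\Z^2$. The class $\omega_{a,b}$ is holomorphic exactly when $\langle a\rangle+\langle b\rangle<1$, so its CM type is $1-\varepsilon_{a,b}$.

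The Frobenius endomorphism of $\bar J$ sends $\omega_{a,b}$ to a non-zero algebraic multiple of $\beta_p(pa,pb)^{-1}\omega_{pa,pb}$; see \cite{Katz, Coleman}. The corresponding divisor class on $\bar J\times\bar J$ therefore contains the monomial $\omega_{pa,pb}\otimes\omega_{-a,-b}$ with such a coefficient. The character of this monomial is $\varepsilon_{a,b}(u)-\varepsilon_{a,b}(pu)$. By Proposition \ref{prop_theta}, $\beta_p(a,b)$ represents $\theta(\chi_{a,b})$, where
\[
\chi_{a,b}(u)=\varepsilon_{a,b}(u)-\varepsilon_{a,b}(p^{-1}u).
\]
Since $\varepsilon_{a,b}$ takes the values $0$ and $1$, both $\chi_{a,b}$ and $\chi_{a,b}-\chi_{a',b'}$ are bounded by $2$. Theorem \ref{thm_main}(a) and the equality $\theta(0)=1$ finish the proof.
\end{proof}

Take $M=11$ and $p\equiv3\pmod{11}$. On $\cD=(1,3,9,5,4)$, listed in this order, we have
\[
\chi_{1/11,\,1/11}=(0,0,1,-1,0),\qquad \chi_{3/11,\,3/11}=(0,1,-1,0,0).
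\]
Their difference $(0,-1,2,-1,0)$ is not a multiple of a function with values in $\{0,\pm1\}$, so this case is genuinely quadratic. We conclude that
\[
\frac{\Gamma_p(1/11)^2\,\Gamma_p(6/11)}{\Gamma_p(3/11)^2\,\Gamma_p(2/11)}
\]
is transcendental. The two functions satisfy (i) and (ii), so this instance follows from Theorem \ref{thm_quot} without \eqref{equ_hodge}.

\section{Proof of Theorem \ref{thm_quot}}\label{sec_proof}

Assume that $\theta(f)/\theta(f')$ is algebraic. We construct $\xi$ and prove \eqref{equ_upper} and \eqref{equ_lower}. Constants denoted by $C$ or implied by $\gg$ do not depend on $x$. Constants $C_w$ depend in addition on a place $w$, and equal $1$ for almost all $w$.

\medskip
\noindent{\bf The foliation.}
Let $F$ be the maximal totally real subfield of $L$. Choose polarizations $\lambda_2,\lambda_4$ of $A_2,A_4$ whose Rosati involutions induce $c$. Two such polarizations of $\bar A_1$ differ by a totally positive element of $F$. After multiplying $f$ by an integer, $f^*\lambda_2$ therefore lifts to a polarization $\lambda_1$ of $A_1$. In the same way we obtain $\lambda_3=f'^*\lambda_4$.

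Fix a prime $\gq\nmid 2p$ of $F$ which is inert in $L$, and a totally positive $\nu\in\cO_F$ of valuation $1$ at $\gq$. Polarize $B=A_1\times A_2$ by $\lambda_1\times\nu\lambda_2$, and $B'=A_3\times A_4$ by $\lambda_3\times\nu\lambda_4$. Let $G$ be the special unitary group of the Hermitian form $\diag(1,\nu)$ on $L^2$, viewed as a group over $\Q$, and put $n=\dim G$. It is the norm one group of a totally definite quaternion algebra $D$ over $F$. Through $f$ and $f'$, the group $G(\Q)$ acts on $\bar B$ and $\bar B'$ by $L$-linear quasi-isogenies preserving the polarizations.

We write $H(\cdot)$ for the dual of $H^1_{\dR}$, and $\cH(\cdot)$ for the part on which $L$ acts through its inclusion into $\Qb$. Let $e_i\in\cH(A_i)$ be dual to $\omega_i$. By \eqref{equ_theta_f}, the isomorphism
\[
\iota:\cH(B)\to\cH(B'),\qquad e_1\mapsto e_3,\quad e_2\mapsto\frac{\theta(f')}{\theta(f)}\,e_4
\]
is $G$-equivariant over $\Qb_p$. By our assumption, it is defined over $\Qb$.

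Fix an integer $n_0\ge3$ prime to $p$, and level $n_0$ structures on $B$ and $B'$. Let $K\supset L$ be a number field over which all these data are defined and the $A_i$ have everywhere good reduction.

Consider the moduli space over $K$ of polarized abelian varieties with $\cO_L$-action and level $n_0$ structure, with the signature and the degree of $B$. Let $X$ be the union of the components on which the rational Tate module at $\gq$ is anisotropic. It contains $B$, by the choice of $\nu$. It is a union of compact unitary Shimura varieties, so it is smooth and projective. Its dimension is the number of pairs $\{\sigma,c\sigma\}$ with $\chi(\sigma)\ne0$. Define $X'$ from $B'$ likewise, and put $d=\dim(X\times X')$. By (ii), $d\ge1$.

The universal families give rank two bundles $\cH,\cH'$ on $X\times X'$ with flat connections. Let $\bar P$ be the bundle of lines in $\Hom(\cH,\cH')$, and let $P\subset\bar P$ be the open set of isomorphisms. The connections define a foliation of $P$ over $K$, with leaves of dimension $d$. One of $X,X'$ has positive dimension, and its monodromy group is Zariski dense in $PGL_2$ by Borel's density theorem. Hence the Zariski closure of the leaf through $y_0=(B,B',\iota)$ has dimension greater than $d$.

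Let $\A^p$ be the ring of finite adeles away from $p$. The group $G(\A^p)$ acts on the rational Tate module of $B$, identified with that of $\bar B$. For $g\in G(\A^p)$, let $B_g$ be the abelian variety prime-to-$p$ isogenous to $B$ whose Tate module and level structure are the images of those of $B$ under $g$. Define $B'_{g'}$ likewise. Transporting $\iota$ by the quasi-isogenies gives a point
\[
y(g,g')=(B_g,B'_{g'},\iota)\in P(\Qb).
\]
It depends only on the classes of $g,g'$ modulo an open compact subgroup $U\subset G(\A^p)$, which we take to be a product of local groups.

An element $s\in\Gal(\Qb/K)$ acts on the Tate module of $A_i$ by a scalar $a_i(s)\in(L\otimes\A^p)^*$. Put $\rho=\diag(a_1,a_2)$ and $\rho'=\diag(a_3,a_4)$. These are unitary similitudes which fix the level structures. Therefore
\begin{equation}\label{equ_galois}
y(g,g')^s=y(\rho g\rho^{-1},\rho'g'\rho'^{-1}).
\end{equation}

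\medskip
\noindent{\bf The $p$-adic position of the translates.}
Fix an order $\cO_D\subset D$ and a large integer $a$. Let $\gn$ be $p^a$ times the trace zero part of $\cO_D\otimes\Z_p$. Put $N_r=\exp(p^r\gn)$, $N=N_0$, and $\Gamma=G(\Q)\cap N$. The group $N\subset G(\Q_p)$ is open and torsion-free, $N_r$ is normal in it, and $\exp$ induces a bijection $\gn/p^r\gn\to N/N_r$. The set $\Gamma\backslash G(\A^p)/U$ is finite, by the finiteness of class numbers.

\begin{lem}\label{lem_charts}
There are a finite extension $E$ of $\Q_p$ and analytic maps $\Psi_{g,g'}:N\times N\to P(E)$, depending only on $gU$ and $g'U$, with the following properties.
\begin{enumerate}
\item $\Psi_{g,g'}(1,1)=y(g,g')$.
\item $\Psi_{\gamma g,\gamma'g'}(\gamma h,\gamma'h')=\Psi_{g,g'}(h,h')$ for $\gamma,\gamma'\in\Gamma$.
\item The map $e\mapsto\Psi_{g,g'}(he,h'e)$ is tangent to the foliation. After extension of scalars to $\Qb_p$, its differential is onto the tangent space of the leaf.
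\end{enumerate}
\end{lem}

\begin{proof}
Take $E\supset K$ with a large enough residue field. Let $B_0$ be the reduction of $B$ modulo $p^2\cO_E$. The de Rham homology $\mathbf H$ of $B$ over $\cO_E$ is the value of the Dieudonn\'e crystal of $B_0$ on $\cO_E$. By rigidity of quasi-isogenies, $D\subset\End(B_0)\otimes\Q$, and the resulting action on $\mathbf H\otimes\Q$ is the one given by \cite{BO}. For $a$ large, we have $N\subset1+p^2\End(B_0)\otimes\Z_p$.

For $h\in N$, the filtration $h\Fil\subset\mathbf H$ is congruent to the Hodge filtration $\Fil$ modulo $p^2$. It is $\cO_L$-stable and isotropic. By Grothendieck--Messing theory \cite{Messing}, it defines a lift $B(h)$ of $B_0$ with its action and polarization.

The same construction over $\cO_E\langle z_1,\dots,z_n\rangle$, where the $z_i$ are coordinates of $\log h$ in a basis of $\gn$, shows that $B(h)$ varies analytically. This family is constant modulo $p^2$. So its de Rham homology is identified with $\mathbf H$, and the identification is horizontal. Define $B'(h')$ in the same way, and put
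\[
\Psi_{g,g'}(h,h')=\bigl(B(h)_g,\ B'(h')_{g'},\ h'\iota h^{-1}\bigr).
\]
Property (1) is clear. An element $\gamma\in\Gamma$ is a prime-to-$p$ quasi-isogeny of $B_0$ which carries $h\Fil$ to $\gamma h\Fil$. It therefore lifts to an isomorphism $B(h)_g\to B(\gamma h)_{\gamma g}$, which gives (2). By (2), finitely many maps account for all the images, so one finite extension $E$ suffices.

Since $\iota$ is equivariant, $h'e\iota e^{-1}h^{-1}$ does not depend on $e$. This is the tangency in (3).

For the surjectivity, note that $G$ is over $\Qb_p$ a product of copies of $SL_2$, one for each pair $\{\sigma,c\sigma\}$. Each copy acts on the $\sigma$-parts of $H(B)$ and $H(B')$ by its standard representation. If $\chi(\sigma)\neq0$, the $\sigma$-part of $\Fil$ is a coordinate axis, determined by the sign of $\chi(\sigma)$. The tangent space of $X$ is the sum of the tangent spaces of the corresponding projective lines at these axes. The same holds for $X'$ and $\chi'$. By (i), the two axes are different whenever both occur. Since $SL_2$ is transitive on pairs of distinct lines, the differential is onto.
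\end{proof}

Embed $\bar P$ into a projective space, and let $R_1,R_2,\dots$ be finitely many forms of equal degree over $K$ which cut out $\bar P\setminus P$. Choose algebraic numbers $\alpha_j$ which are linearly independent over $E$. The set $P^\circ$ where $\sum\alpha_jR_j\ne0$ is an affine open subset of $P$ containing $P(E)$. We enlarge $K$ so that it contains the $\alpha_j$.

Fix a closed embedding of $P^\circ$ into an affine space of dimension $b$. We order the coordinates so that the first $d+1$ are algebraically independent on the formal leaf through $y_0$. Fix finitely many derivations $\partial_j$ of $K[P^\circ]$ which generate the tangent module of the foliation, and extend them to polynomial vector fields. A function vanishes to order $t$ along the leaf at $y$ if and only if it is killed at $y$ by all words of length less than $t$ in the $\partial_j$.

Let $Z_1,\dots,Z_n$ be a basis of $\gn$, and put $e(z)=\exp(p^{r_0}\sum z_iZ_i)$. By Lemma \ref{lem_charts} and the compactness of $N\times N$, we can fix $r_0$ such that the following holds for all $g,g'$.
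\begin{equation}\label{equ_uniform}
\parbox{0.85\textwidth}{The coordinates of $\Psi_{g,g'}(e(z),e(z))$ are power series bounded by $C$ on the polydisc $|z|_p\le p$. Each vector $\partial_j$ at $y(g,g')$ is the image of a tangent vector at $z=0$ of norm at most $C$.}
\end{equation}

\medskip
\noindent{\bf The set of translates.}
Let $x$ be large. Let $S$ be the set of primes $\ell\in(x,2x]$ whose Frobenius in $\cG$ is $c$. Then $|S|\gg x/\log x$. These primes are unramified in $K$ and prime to all the fixed data.

For $\ell\in S$, choose a prime $\gl\mid\ell$ of $F$. It has degree one and is inert in $L$. The factor $G_\gl$ of $G(\Q_\ell)$ is isomorphic to $SL_2(\Q_\ell)$ and acts on a tree of valency $\ell+1$. The component of $U$ at $\gl$ is the stabilizer of the vertex $o$ given by the standard lattice. The neighbours of $o$ are the isotropic lines in $\F_{\ell^2}^2$. They form a torsor under $\mu_{\ell+1}$, on which $\diag(a_1,a_2)$ acts through $a_2/a_1$.

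Call $g\in\prod_{\ell\in S}G_\gl$ {\sl small} if $g_\gl o$ is at distance $0$ or $2$ from $o$ for every $\ell\in S$. Put
\[
\Sigma=\{y(g,g'):\ g,\ g'\ \text{small}\}\subset P^\circ(\Qb).
\]
This set contains $y_0$, it is Galois-stable by \eqref{equ_galois}, and $\log|\Sigma|\le Cx$. We say that $\ell$ is {\sl good} for a small pair $(g,g')$ if some neighbour of $o$ is adjacent to both $g_\gl o$ and $g'_\gl o$. Set $k=10n$.

\begin{lem}\label{lem_galois}
Let $(g,g')$ be small. The set of $s\in\Gal(\Qb/K)$ such that at least $k$ primes are good for $(\rho g\rho^{-1},\rho'g'\rho'^{-1})$ has Haar measure $\gg(\log x)^{-k}$.
\end{lem}

\begin{proof}
For each $\ell\in S$, choose neighbours $v,v'$ of $o$ adjacent to $g_\gl o$ and $g'_\gl o$ respectively. The prime $\ell$ is good for the conjugate pair if $\rho v=\rho'v'$. This means that
\[
\kappa_\ell(s)=\frac{a_1(s)a_4(s)}{a_2(s)a_3(s)}\bmod\gl\ \in\ \mu_{\ell+1}
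\]
takes one prescribed value.

Let $w\mid\ell$ be a place of $K$. The elements of $\cG$ which carry $\gl$ to the prime of $L$ below $w$ form a pair $\{\sigma,c\sigma\}$. By the theory of complex multiplication \cite[Section 7]{ST}, inertia at $w$ acts on $A_i[\gl]$ by one of the two fundamental characters $\varpi,\varpi^\ell$ of level two, according to the value $\Phi_i(\sigma)$. These characters are onto $\F_{\ell^2}^*$, as $w$ is unramified over $\ell$. So on this inertia group
\[
\kappa_\ell=\varpi^{\pm(\ell-1)(\chi-\chi')(\sigma)}.
\]
By (ii), we can choose $w$ with $(\chi-\chi')(\sigma)=\pm1$. The inertia group then maps onto $\mu_{\ell+1}$. It lies in the kernel of $\kappa_{\ell'}$ for $\ell'\ne\ell$, because the $A_i$ have good reduction.

Hence $(\kappa_\ell)_{\ell\in S}$ is surjective. The events $\rho v=\rho'v'$ are thus independent, with probabilities at least $\eta=1/(2x+1)$. At least $k$ of them occur with probability at least $\binom{|S|}{k}\eta^k(1-\eta)^{|S|}\gg(\log x)^{-k}$.
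\end{proof}

\begin{lem}\label{lem_equi}
There is a constant $c_0>0$ with the following property. Suppose that $k$ primes are good for a small pair $(g,g')$, and that $p^r\le c_0x^2$. Then every coset of $N_r$ in $N$ contains an element $e$ with $\Psi_{g,g'}(e,e)\in\Sigma$.
\end{lem}

\begin{proof}
For each of the $k$ good primes, let $v$ be the common neighbour. Put $W=N_r\times U$. Let $W'$ be obtained from $W$ by replacing $\Stab(o)$ with $\Stab(v)$ at these primes.

Give the compact quotient $G(\Q)\backslash(G(\Q_p)\times G(\A^p))$ its invariant probability measure. For $e\in N$, let $\phi$ and $\phi'$ be the indicator functions of the images of $W$ and $eW'$. The group $G(\Q)$ is discrete and $N$ is torsion-free, so these two sets map injectively. The groups $\Stab(o)$ and $\Stab(v)$ have equal volume. Therefore $\phi$ and $\phi'$ have the same mean $\mu$, and $\mu\gg p^{-rn}$.

Let $\Pi_o,\Pi_v$ be the operators of averaging over the two stabilizers. We claim that $\Pi_o\Pi_v$ has norm at most $2\ell^{-1/4}$ on functions of mean zero. Indeed, a non-trivial automorphic representation of $G$ occurs in the restriction of an infinite-dimensional automorphic representation of $D^*$ \cite{LL}. The latter corresponds to a cuspidal representation of $GL_2$ over $F$ \cite{JL}. If there is a non-zero vector fixed by $\Stab(o)$, then a twist of this cuspidal representation is unramified at $\gl$. The norm in question is at most the modulus of its Hecke eigenvalue divided by $\ell+1$. By \cite{GJ}, that modulus is at most $\ell^{3/4}+\ell^{1/4}$, which proves the claim.

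For large $x$, we have $2\ell^{-1/4}\le x^{-1/5}$. Since $\phi$ is fixed by every $\Pi_o$ and $\phi'$ by every $\Pi_v$, we obtain
\[
\langle\phi,\phi'\rangle\ \ge\ \mu^2-x^{-k/5}\mu\ =\ \mu(\mu-x^{-2n}).
\]
This is positive if $c_0$ is small enough. So there is $\gamma\in G(\Q)\cap WW'e^{-1}$.

We have $\gamma\in\Gamma$ and $\gamma^{-1}\in eN_r$. At the $k$ good primes, $\gamma$ lies in $\Stab(o)\Stab(v)$, so it carries the neighbours of $v$ to vertices at distance $0$ or $2$ from $o$. At all other primes away from $p$, it lies in $U$. Hence $\gamma g$ and $\gamma g'$ are congruent modulo $U$ to small elements. By Lemma \ref{lem_charts}, $\Psi_{g,g'}(\gamma^{-1},\gamma^{-1})=y(\gamma g,\gamma g')\in\Sigma$.
\end{proof}

\begin{lem}\label{lem_height}
The logarithmic Weil height of the coordinates of $y\in\Sigma$ satisfies $\hgt(y)\le Cx$.
\end{lem}

\begin{proof}
The determinant $\omega$ of the Hodge bundle is ample on $X\times X'$. So $\bar P$ is embedded by sections $\tau_j$ of some $\omega^{m_1}\otimes\cO(m_2)$. It suffices to bound the height in this embedding. The value of $\tau_j$ is a function of the two abelian varieties, a generator $\Omega$ of $\omega$, and the homomorphism $\iota$.

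Give de Rham homology and $\omega$ their Hodge norms at the infinite places, and the norms of the integral lattices at the finite places. At points with good reduction,
\[
|\tau_j|_w\le C_w\,\|\Omega\|_w^{-m_1}\,\|\iota\|_w^{m_2}.
\]
At an infinite place this follows from compactness. For the finite places, normalize in $X\times X'$ the moduli stack over $\cO_K$ without level structure. This gives a model of finite type to which all points with good reduction extend. A fixed integer multiple of $\tau_j$ extends to this model.

Now take for $\Omega$ and $\iota$ the transports of fixed ones at $y_0$. The quasi-isogenies $B_g\to B$ and $B'_{g'}\to B'$ respect the polarizations, so they preserve Hodge norms. They and their inverses become homomorphisms after multiplication by $\Delta=\prod_{\ell\in S}\ell$. Hence $|\tau_j|_w\le C_w$ at infinite places, and $|\tau_j|_w\le C_w|\Delta|_w^{-C}$ at finite places. Summing over $w$ gives $\hgt(y)\le C\log\Delta+C\le Cx$.
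\end{proof}

For a power series $\varphi$ in $n$ variables over a finite extension of $\Q_p$, let $\|\varphi\|_R$ be its Gauss norm on the polydisc of radius $R$.

\begin{lem}\label{lem_schwarz}
Let $\varphi$ converge on the polydisc $|z|_p\le p$. Suppose that every residue class of $\Z_p^n$ modulo $p^r$ contains a zero of $\varphi$ of order at least $t$. Then $\|\varphi\|_1\le p^{-tp^r}\|\varphi\|_p$.
\end{lem}

\begin{proof}
We may assume $\varphi\ne0$. Let $\bar\varphi$ be the reduction of $\varphi$, scaled to norm $1$ on the unit polydisc. It is a non-zero polynomial.

By \cite{DKSS}, the sum of the multiplicities of a non-zero polynomial at the points of $\F_p^n$ is at most $p^{n-1}$ times its degree. So there is $z_0\in\Z_p^n$ at whose reduction $\bar\varphi$ has multiplicity $j\le\deg\bar\varphi/p$. In $\varphi(z_0+pz)$, some term of degree $j$ is larger than all terms of higher degree. Hence the reduction of this series has degree at most $j$.

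After $r$ such steps, we reach a residue class modulo $p^r$ on which the reduction has degree at most $\deg\bar\varphi/p^r$. That class contains a zero of order at least $t$, so $\deg\bar\varphi\ge tp^r$. Finally, $\|\varphi\|_p\ge p^{\deg\bar\varphi}\|\varphi\|_1$.
\end{proof}

\medskip
\noindent{\bf The auxiliary function.}
Put $T=2(d+1)!\,|\Sigma|$, so that $\log T\le Cx$. Let $Q$ be a polynomial over $K$ of degree at most $T$, and let $|Q|_w$ be the maximum of the absolute values of its coefficients. Let $t\ge T$, and let $\partial$ be a word of length at most $t$ in the $\partial_j$. Induction on the length gives
\begin{equation}\label{equ_size}
|\partial Q(y)|_w\le|Q|_w\,C_w^t\,\max(1,|t|_w)^t\,\max(1,\|y\|_w)^{Ct}
\end{equation}
at every place $w$.

We take $Q$ in the first $d+1$ coordinates, and require it to vanish to order $T$ along the leaf at every point of $\Sigma$. There are at least $T^{d+1}/(d+1)!=2|\Sigma|T^d$ unknowns. The conditions have rank at most $|\Sigma|T^d$, and they define a subspace over $K$ because $\Sigma$ is Galois-stable. By \eqref{equ_size} and Lemma \ref{lem_height}, each condition has height at most $CTx$. Siegel's lemma \cite{BV} gives a solution $Q\ne0$ of projective height
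\[
\hgt(Q)\le CTx .
\]
We scale $Q$ so that $|Q|_p=1$ at our fixed $p$-adic place.

Let $t\ge T$ be the least order of vanishing of $Q$ along the leaf at a point of $\Sigma$. It is finite, since $Q$ is not zero on the leaf through $y_0$.

To bound $t$, we use a theorem of Gabrielov \cite{Gabrielov}. Let a polynomial vector field on $\C^b$ be non-zero at a point. Then a polynomial of degree at most $T$ either vanishes on the trajectory through that point, or vanishes there to order at most $CT^{2b}$, where $C$ depends only on $b$ and the degree of the field. Apply this at $y_0$ to a general linear combination of the $\partial_j$. We find that $t\le CT^{2b}$, and so $\log t\le Cx$.

Choose $y=y(g,g')\in\Sigma$ with $(g,g')$ small, and a word $\partial$ of length $t$, such that
\[
\xi=\partial Q(y)\ne0 .
\]

\begin{proof}[Proof of \eqref{equ_upper}]
Apply the product formula to $\xi$. The places above the fixed $p$-adic place of $K$ contribute $-\delta$ times a positive constant. At all other places we use \eqref{equ_size}. Thus
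\[
\delta\le C\bigl(\hgt(Q)+t+t\log t+t\hgt(y)\bigr)\le Ctx .\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{equ_lower}]
Let $s\in\Gal(\Qb/K)$, and let $(g_s,g'_s)$ be the small pair on the right of \eqref{equ_galois}. Then $\xi^s=\partial Q(y^s)$. Put
\[
\varphi_s(z)=Q\bigl(\Psi_{g_s,g'_s}(e(z),e(z))\bigr).
\]
By \eqref{equ_uniform}, $\|\varphi_s\|_p\le C^t$.

All derivatives of $Q$ of order less than $t$ along the leaf vanish at $y^s$. So $\xi^s$ is the value of the $t$-th differential of $\varphi_s$ at $0$ on $t$ of the tangent vectors in \eqref{equ_uniform}. Hence
\[
|\xi^s|_p\le C^t\|\varphi_s\|_1 .
\]
In particular, $-\log|\xi^s|_p\ge-Ct$ for every $s$.

Suppose now that $k$ primes are good for $(g_s,g'_s)$. Let $r$ be the largest integer with $p^{r_0+r}\le c_0x^2$, so that $p^r\gg x^2$. By Lemma \ref{lem_equi}, every residue class of $\Z_p^n$ modulo $p^r$ contains a point $z$ whose image lies in $\Sigma$. By Lemma \ref{lem_charts}(3), $\varphi_s$ vanishes there to order at least $t$. Lemma \ref{lem_schwarz} gives
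\[
-\log|\xi^s|_p\ge tp^r\log p-Ct .
\]
By Lemma \ref{lem_galois}, this holds on a set of $s$ of measure $\gg(\log x)^{-k}$. Averaging over $s$, we obtain
\[
\delta+Ct\gg t\,x^2(\log x)^{-k},
\]
which implies \eqref{equ_lower} for large $x$.
\end{proof}

The inequalities \eqref{equ_upper} and \eqref{equ_lower} contradict each other for large $x$. This proves Theorem \ref{thm_quot}.

\end{document}
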